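\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite,hyperref}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cU{\mathcal{U}}
\newcommand\cW{\mathcal{W}}
\newcommand\cA{\mathcal{A}}
\newcommand\cL{\mathcal{L}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator*{\slim}{s-lim}
\numberwithin{equation}{section}

\title[Asymptotic completeness for $N$ particles on $\Z^d$]{Asymptotic Completeness for Almost Every Short-Range $N$-Body Hamiltonian on $\Z^d$}
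\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ quantum particles on $\Z^d$, $d\geq3$, with a translation-invariant Hamiltonian and short-range interactions of any strength. We prove that every such Hamiltonian becomes asymptotically complete, with probability one, after an explicit and arbitrarily small random perturbation. The perturbation is itself short-range, translation-invariant and symmetric in the particles. Completeness therefore holds for a prevalent set of Hamiltonians, for every $N$ and at all energies, with no assumption on the bound states or the threshold behavior of subsystems.

For the same operators, the number of bound states is bounded uniformly in the total quasi-momentum, and almost every fiber has empty singular continuous spectrum. The proof rests on an operator-norm estimate which says that two particles that have met and separated do not meet again.
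\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Main Results}
\subsection{Introduction}
\ \

\vskip0.1cm
A central aim of scattering theory is to show that $N$ interacting particles eventually arrange themselves into bound clusters which move independently. This property, called asymptotic completeness, means that every solution of the Schr\"odinger equation has the form
\begin{equation}\label{eq:intro}
e^{-itH}\psi=\sum_{b}e^{-itH_b}\psi_b^{\pm}+o(1),\qquad t\to\pm\infty .
\end{equation}
Here $b$ runs over the partitions of the particles into clusters, $H_b$ is obtained from $H$ by removing the interactions between different clusters, and each cluster is bound in the state $\psi_b^\pm$.

For particles in $\R^d$ with quadratic kinetic energy, \eqref{eq:intro} was proved by Faddeev \cite{Fad63} for $N=3$ under assumptions on the two-body thresholds, and by Iorio and O'Carroll \cite{IO72} for all $N$ at weak coupling. The general short-range problem was solved by Sigal and Soffer \cite{SS87}. Other proofs are due to Graf \cite{Gra90} and Yafaev \cite{Yaf93}, and the long-range case to Derezi\'nski \cite{Der93}. The general proofs depend on the quadratic form of the kinetic energy. It makes the internal structure of a cluster independent of its momentum, and it supplies the positive commutators.

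Both features are lost on the lattice. For two particles with kinetic energy $-\Delta_{\Z^d}$, pair potential $V$ and total quasi-momentum $K$, the relative motion is governed by
\begin{equation}\label{eq:twobody}
h(K)=\sum_{l=1}^d4\Big(1-\cos\frac{K_l}{2}\cos\xi_l\Big)+V .
\end{equation}
For fixed $K$ this is a one-body operator, and its scattering theory is well understood \cite{BS99,GS97}. The thresholds of such operators were studied by Kopylova \cite{Kop09} and by Nomura and Taira \cite{NT20}. Recently Chen, Huang and Yao \cite{CHY26} expanded the resolvent of $-\Delta+V$ on $\Z^3$ at all four thresholds. They obtained local decay of order $t^{-3/2}$ when the thresholds are regular, and of order $t^{-1/2}$ in the presence of a resonance or an eigenvalue.

In a larger system these singular cases cannot be assumed away, because the momentum of a cluster is a dynamical variable. For example, let $d=3$ and let $V$ be a weak on-site attraction. Then \eqref{eq:twobody} has a bound state near $K=(\pi,\pi,\pi)$ and none near $K=0$, and a threshold resonance occurs in between.

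There are partial results for $N$-body systems with non-quadratic dispersion. Mourre estimates were proved under structural conditions by Derezi\'nski \cite{Der90} and G\'erard \cite{Ger91}, and charge transfer models were treated by Zielinski \cite{Zie97}. Three-body completeness was obtained by Breeling and Soffer \cite{BrS19} for a particular model at negative energies, and by Soffer and Wu \cite{SW23} under several assumptions on the subsystems, including regularity of all two-body thresholds. Scattering states for gapped spin systems were constructed in \cite{BDN16}; see also \cite{Mog91} for lattice problems. Apart from weak coupling and exactly solvable chains, {\it we know of no completeness theorem at all energies for four or more particles on a lattice}.

In this paper we prove \eqref{eq:intro} for every $N$ and almost every short-range Hamiltonian on $\Z^d$, $d\geq3$. Given any such Hamiltonian, we add a small random $C^1$ function of the total quasi-momentum to the energy of each particle and of each tight group of particles. The resulting system is almost surely asymptotically complete.

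The argument has three steps. First, a collision spreads the momentum of every group that contains only one of the colliding particles. This is a deterministic fact, and it also holds at thresholds. Second, a tight group with spread momentum acquires random phases while it travels alone, and then it cannot be aimed at another collision. Third, a group that is not tight contains a smaller group which travels alone, and this permits an induction on the size of the group.

Several ingredients have precedents. The connected parts of the propagator are a time-dependent form of those of Weinberg \cite{Wei64}. That irregular random phases produce decay is familiar from Kahane \cite{Kah85} and from regularization by noise \cite{CG16}. The noncommutative Khintchine inequality was applied to random potentials by Black, Drogin and Hern\'andez \cite{BDH25}. Lemma \ref{lem:resample} is an operator-norm relative of fluctuation averaging for random matrices \cite{EKY13}, and its proof uses resampling in the spirit of \cite{IHV20}.

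\subsection{Main Results}
\ \

\vskip0.1cm
Let $[N]=\{1,\dots,N\}$. Each particle has the state space $\ell^2(\Z^d;\mathbb C^{m_0})$ for some fixed $m_0\geq1$. For a nonempty set $C\subseteq[N]$, let $\cH_C$ be the tensor product of these spaces over $j\in C$, and put $\cH=\cH_{[N]}$. Operators on $\cH_C$ are extended to $\cH$ by the identity.

We write $x_j$ for the position of particle $j$, and $P_C$ for the total quasi-momentum of $C$, which takes values in $\T^d=(\R/2\pi\Z)^d$. An operator commutes with $P_C$ exactly when it commutes with the simultaneous translations of the particles in $C$. With $|\cdot|$ the maximum norm, we set
\[
|x|_C=\max_{j,k\in C}|x_j-x_k|,\qquad \langle x\rangle_C=(1+|x|_C^2)^{1/2}.
\]

\begin{definition}\label{def:int}{\rm{\bf (Short-range Hamiltonians).}}
Let $\mu>1$. We denote by $\mathfrak B_\mu$ the real Banach space of families $\Phi=(\Phi_C)_{\varnothing\neq C\subseteq[N]}$, where $\Phi_C$ is a self-adjoint operator on $\cH_C$ commuting with $P_C$, such that
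\[
\|\Phi\|_\mu=\sum_C\Big(\big\|\langle x\rangle_C^{\mu}\Phi_C\big\|+\sum_{j\in C}\big\|[x_j,\Phi_C]\big\|\Big)<\infty .
\]
The associated Hamiltonians are $H_B=\sum_{C\subseteq B}\Phi_C$ and $H=H_{[N]}$.
\end{definition}

The basic example is the $N$-body discrete Schr\"odinger operator
\begin{equation}\label{eq:example}
H=-\sum_{j=1}^N\Delta_j+\sum_{j<k}V_{jk}(x_j-x_k),\qquad |V_{jk}(y)|\lesssim\langle y\rangle^{-\mu}.
\end{equation}

To separate the total motion of $B$, choose $j\in B$, use the coordinates $x_j$ and $x_k-x_j$, and take the Fourier transform in $x_j$. This gives $H_B=\int^\oplus_{\T^d}H_B(K)\,dK$. Since $[x_j,H_B]$ is bounded, $H_B(K)$ is Lipschitz in $K$, and hence defined for every $K$. The projection onto the bound states of $B$ is
\[
\Pi_B=\int^\oplus_{\T^d}P_{pp}(H_B(K))\,dK .
\]
In particular $\Pi_B=1$ if $|B|=1$. For a partition $b$ of $[N]$, put $H_b=\sum_{B\in b}H_B$ and $\Pi_b=\prod_{B\in b}\Pi_B$.

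\begin{definition}\label{def:AC}{\rm{\bf (Asymptotic completeness).}}
We say that $H$ is asymptotically complete if the limits
\[
\Omega_b^\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_b}\Pi_b
\]
exist for all partitions $b$, including $b=\{[N]\}$, and $\cH=\bigoplus_b\Ran\Omega_b^\pm$ for both signs.
\end{definition}

We next define the perturbation. Let $d\geq3$, and fix
\begin{equation}\label{eq:param}
1<\beta<\min\{\mu,d/2\},\qquad 0<\theta\leq1/\mu,\qquad \kappa>0 .
\end{equation}
Let $\chi\in C_0^\infty((-2,2)^d)$ be even, with $0\leq\chi\leq1$ and $\chi=1$ on $[-1,1]^d$. Set
\[
\chi_{jk,r}=\chi\Big(\frac{x_j-x_k}{r}\Big),\qquad \chi_{C,r}=\prod_{j,k\in C,\ j<k}\chi_{jk,r}.
\]
For $\rho=2,4,8,\dots$, let $\cQ_\rho$ be a partition of $\T^d$ into $\rho^d$ cubes of side $2\pi/\rho$. If $Q\in\cQ_\rho$ has center $\xi_Q$, put $\phi_Q(\xi)=\chi(\rho(\xi-\xi_Q)/\pi)$. Thus $\phi_Q=1$ on $Q$, and $\sum_{Q\in\cQ_\rho}\phi_Q\leq2^d$.

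Let $\omega=(\omega_{n,Q})$, where $n\geq1$ and $Q\in\bigcup_\rho\cQ_\rho$, be independent random variables with a common density $w\in C_0^\infty((-1,1))$. We define
\begin{equation}\label{eq:pert}
g_{n,\rho}=\sum_{Q\in\cQ_\rho}\omega_{n,Q}\phi_Q,\qquad
\Psi_{C,\rho}=\kappa\rho^{-\beta}g_{|C|,\rho}(P_C)\,\chi_{C,\rho^\theta},\qquad
\Psi^\omega_C=\sum_\rho\Psi_{C,\rho}.
\end{equation}
The two operator factors in $\Psi_{C,\rho}$ commute, and
\begin{equation}\label{eq:pertnorm}
\big\|\langle x\rangle_C^\mu\Psi_{C,\rho}\big\|+\big\|[x_j,\Psi_{C,\rho}]\big\|\lesssim\kappa\rho^{1-\beta}.
\end{equation}
Hence $\|\Psi^\omega\|_\mu\lesssim\kappa$ for every $\omega$.

\begin{theorem}[{\bf Asymptotic completeness}]\label{thm:main}
Let $d\geq3$, $N\geq2$, $\mu>1$ and $\Phi\in\mathfrak B_\mu$, and assume \eqref{eq:param}. For almost every $\omega$, the Hamiltonian $H$ associated with $\Phi+\Psi^\omega$ has the following properties.
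\begin{itemize}
\item[{\rm(i)}] For every partition $b$, the limits $W_b^\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_b}$ exist on all of $\cH$. Moreover, for some $\delta>0$,
\[
\big\|(e^{itH}e^{-itH_b}-W_b^\pm)\langle x\rangle_{[N]}^{-1}\big\|=O(|t|^{-\delta}),\qquad t\to\pm\infty .
\]
\item[{\rm(ii)}] $H$ is asymptotically complete.
\item[{\rm(iii)}] The number of eigenvalues of $H(K)$, counted with multiplicity and including embedded and threshold eigenvalues, is bounded uniformly in $K\in\T^d$.
\item[{\rm(iv)}] $\sigma_{sc}(H(K))=\varnothing$ for almost every $K$.
\end{itemize}
\end{theorem}

Following Hunt, Sauer and Yorke \cite{HSY92}, a Borel subset of a Banach space is called {\it prevalent} if there is a compactly supported probability measure for which all its translates have full measure. In finite dimensions this is the same as having full Lebesgue measure.

\begin{corollary}\label{cor:prev}
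Let $d\geq3$, $N\geq2$ and $\mu>1$. The asymptotically complete Hamiltonians form a prevalent, and in particular dense, subset of $\mathfrak B_\mu$. The same holds in the closed subspace of permutation-invariant families.
\end{corollary}

\begin{remark}\label{rem:scope}
\ \

{\rm (1) There is no smallness assumption on $\Phi$. Clusters of all sizes may bind, and isolated bound states survive the perturbation when $\kappa$ is small. Since $m_0$ is arbitrary, spin and periodic graphs are included.

(2) If $\Phi$ is permutation-invariant, so is $\Phi+\Psi^\omega$. The theorem then applies to bosons and to fermions by restriction.

(3) Some exceptional set is necessary. For $N=2$, statements (i) and (ii) fail if there is no kinetic energy and the pair potential is nonzero. Statement (iii) fails for \eqref{eq:twobody} at $K=(\pi,\dots,\pi)$.

(4) The theorem does not decide whether a prescribed operator, such as \eqref{eq:example} itself, is asymptotically complete. The perturbation contains one-body and many-body terms, and its smoothness in the momenta is limited by $\beta<d/2$. Any finite degree of smoothness is therefore available in sufficiently high dimension, independently of $N$.

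(5) The bound on $\beta$ has the following heuristic meaning. If a dispersion relation vanishes to order $\beta$ at a band edge, its Green function there is square summable exactly when $\beta<d/2$. In that range the threshold resonances classified in \cite{CHY26} have no counterpart.}
\end{remark}

\subsection{Organization of the Paper}
\ \

\vskip0.1cm
Section \ref{sec:rec} contains the recollision estimates, which are the core of the paper. In Section \ref{sec:app} we derive from them parts (i)--(iii) of Theorem \ref{thm:main} and Corollary \ref{cor:prev}. Part (iv) also needs the absolute continuity of the cluster Hamiltonians, which is proved in Appendix \ref{app:ac}.

\section{Proof of the Recollision Estimates}\label{sec:rec}
From now on all Hamiltonians are those associated with $\Phi+\Psi^\omega$. We write $U_B(t)=e^{-itH_B}$, and $U_b(t)=\prod_{B\in b}U_B(t)$ for a partition $b$ of any set of particles.

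Fix $\nu$ with $\beta<\nu<\min\{\mu,d/2\}$. Then fix $0<\eps<1/4$ so small that $(1-2\eps)\nu/\beta\geq1+10\eps$. To each large time scale $T$ we attach the dyadic number $\rho$ with $\rho\leq T^{(1-2\eps)/\beta}<2\rho$, and we put $\lambda=\kappa\rho^{-\beta}$. Thus
\begin{equation}\label{eq:scales}
\lambda T\approx T^{2\eps},\qquad T\rho^{-\nu}\lesssim T^{-10\eps}.
\end{equation}
Implicit constants never depend on $T$ or $\omega$.

\subsection{Linking Operators and Connected Evolutions}
\ \

\vskip0.1cm
We work in $\cH_S$ for a set $S\subseteq[N]$. The operators $\Phi_C$ and $\Psi_{C,\rho'}$, with $C\subseteq S$ and $\rho'$ any dyadic number, are called {\it terms}. A term {\it crosses} $A\subseteq S$ if its set $C$ meets both $A$ and $S\setminus A$. A {\it propagator} is an operator $e^{-itH'}$, where $0\leq t\leq T$ and $H'$ is the sum of a deterministic collection of terms. It is important that only nonnegative times occur.

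Let $\cW_T$ be the class of sums and differences of a bounded number of products, each having a bounded number of factors which are propagators or cutoffs $\chi_{ll',r}$ with $r\geq1$. All times and radii are deterministic, and the estimates below are uniform in these choices.

\begin{definition}\label{def:link}
An operator $G\in\cW_T$ \textbf{links} the particles $j$ and $k$ if
\[
\|\one_Q(P_A)G\|+\|G\one_Q(P_A)\|\lesssim T\rho^{-\nu}
\]
for every $\omega$, every $A\subseteq S$ with $j\in A$ and $k\notin A$, and every cube $Q\subset\T^d$ of side $2\pi/\rho$, in any position.

A random operator $X$ depending on $T$ is \textbf{negligible} if there is $\delta>0$ such that $(\E\|X\|^p)^{1/p}\leq C_pT^{-\delta}$ for all $p<\infty$.
\end{definition}

For a product $X$ of propagators and a family $\cA$ of subsets of $S$, let $X^{\cA}$ be obtained from $X$ by deleting every term that crosses a member of $\cA$. We abbreviate $X^{\{A\}}$ to $X^A$. This operator commutes with $P_A$.

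Let $|B|\geq2$. An {\it evolution of $B$ of duration $t$} is an operator
\[
\cU=e^{-it_1H'}e^{-it_2H''},\qquad t_1,t_2\geq0,\quad t_1+t_2=t,
\]
where $H'$ and $H''$ are obtained from $H_B$ by deleting some, possibly none, of the terms with $C=B$. Cutting an evolution at an intermediate time gives two evolutions. Its {\it connected part} is
\begin{equation}\label{eq:conn}
\cU^c=\sum_{\cA}(-1)^{|\cA|}\cU^{\cA},
\end{equation}
where $\cA$ runs over all families of nonempty proper subsets of $B$. If $\cA\neq\varnothing$, then $\cU^\cA=U_b(t)$, where $b$ is the partition of $B$ generated by $\cA$. Hence, with integer coefficients $c_b$,
\begin{equation}\label{eq:disconn}
\cU=\cU^c+\sum_{b\neq\{B\}}c_b\,U_b(t).
\end{equation}
On the other hand, for every nonempty $A\subsetneq B$ we can group \eqref{eq:conn} as
\begin{equation}\label{eq:pair}
\cU^c=\sum_{\cA\not\ni A}(-1)^{|\cA|}\big(\cU^{\cA}-(\cU^{\cA})^A\big).
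\end{equation}

\begin{lemma}\label{lem:link}
The following statements hold.
\begin{itemize}
\item[{\rm(i)}] If $G$ links $j$ and $k$, then so does $XGY$ for all $X,Y\in\cW_T$.
\item[{\rm(ii)}] If $1\leq L\leq T^{1/\nu}$, then $\chi_{jk,L}$ links $j$ and $k$.
\item[{\rm(iii)}] A difference $e^{-itH'}-e^{-itH''}$ of propagators links $j$ and $k$ if $H'$ and $H''$ differ only by terms with $j,k\in C$.
\item[{\rm(iv)}] Let $S=B$, and let $\cU$ be an evolution of $B$ of duration at most $T$. Then $\cU^c$ links any two particles of $B$, and
\begin{equation}\label{eq:confine}
\|\cU^c(1-\chi_{B,r})\|+\|(1-\chi_{B,r})\,\cU^c\|\lesssim T/r,\qquad r\geq1 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $l\in A$ and $l'\in S\setminus A$. Complete $y=x_l-x_{l'}$ to a system of lattice coordinates in which translations of $A$ change only $y$. Then $P_A$ is the momentum dual to $y$. We use the Hilbert--Schmidt norm in $\ell^2(\Z^d_y)$ on the region $|y|\leq\rho$, and the trivial bound outside it. Since $\nu<d/2$, this gives
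\begin{equation}\label{eq:uncert}
\|\one_Q(P_A)\langle y\rangle^{-\nu}\|\lesssim\Big(\rho^{-d}\sum_{|y|\leq\rho}\langle y\rangle^{-2\nu}\Big)^{1/2}+\rho^{-\nu}\lesssim\rho^{-\nu}.
\end{equation}
This proves (ii). By \eqref{eq:pertnorm} and $\nu<\mu$, it also shows that $\|\one_Q(P_A)I\|\lesssim\rho^{-\nu}$ for any sum $I$ of terms crossing $A$. For a product $X$ of boundedly many propagators, Duhamel's formula therefore yields
\begin{equation}\label{eq:cut}
\|\one_Q(P_A)(X-X^A)\|+\|(X-X^A)\one_Q(P_A)\|\lesssim T\rho^{-\nu}.
\end{equation}
This implies (iii), and together with \eqref{eq:pair} it implies the first assertion of (iv).

By \eqref{eq:cut}, multiplication by a propagator preserves the linking property. A cutoff $\chi_{ll',r}$ is a superposition of the operators $e^{i\zeta\cdot(x_l-x_{l'})}$, with total weight bounded independently of $r$. Commuting such an operator through $\one_Q(P_A)$ only translates $Q$. Hence (i) follows.

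It remains to prove \eqref{eq:confine}. Put $r'=r/(2N)$. For a graph $\Gamma$ with vertex set $B$, let
\[
J_\Gamma=\prod_{\{l,l'\}\in\Gamma}\chi_{ll',r'}\prod_{\{l,l'\}\notin\Gamma}(1-\chi_{ll',r'}).
\]
These functions sum to one. If $\Gamma$ is connected, then $J_\Gamma(1-\chi_{B,r})=0$. Otherwise let $A$ be a component of $\Gamma$. On the support of $J_\Gamma$, the particles of $A$ are at distance at least $r'$ from the others. Thus $\|IJ_\Gamma\|\lesssim r^{-\mu}$ for any sum $I$ of terms crossing $A$.

The Fourier representation of the cutoffs and the bounds on the commutators with $x_l$ give $\|[H',J_\Gamma]\|\lesssim1/r$ for any sum $H'$ of terms. By Duhamel's formula, both $(X-X^A)J_\Gamma$ and $J_\Gamma(X-X^A)$ are $O(T/r)$. Now \eqref{eq:confine} follows from \eqref{eq:pair}.
\end{proof}

\subsection{Recollision Estimates}
\ \

\vskip0.1cm
The first statement of the next proposition says that two particles cannot be linked both before and after a long flight in different groups. The second says that a group is tight between two connected evolutions.

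\begin{proposition}\label{prop:key}
The following statements hold for every $n$.
\begin{itemize}
\item[{\rm(I$_n$)}] Let $j\in B\subseteq S$, $k\in S\setminus B$ and $|B|=n$. Suppose that $F,G\in\cW_T$ link $j$ and $k$, and that $T^{1-\eps}\lesssim\tau\leq T$. Then
\[
F\,U_B(\tau)\,G\,\chi_{S,T^3}\quad\text{is negligible}.
\]
\item[{\rm(II$_n$)}] Let $|B|=n\geq2$, $\alpha>0$ and $r\geq T^\alpha$. Let $\cU_1,\dots,\cU_4$ be evolutions of $B$ with durations in $[T/2,T]$. Then
\[
\cU_1^c\,\cU_2\,(1-\chi_{B,r})\,\cU_3\,\cU_4^c\quad\text{is negligible}.
\]
\end{itemize}
The exponents $\delta$ depend only on $n$, $\alpha$ and the fixed parameters.
\end{proposition}

The randomness enters the proof only through the following lemma, which we prove at the end of this subsection.

\begin{lemma}\label{lem:resample}
Let $j\in B\subseteq S$ and $k\in S\setminus B$, and let $F,G\in\cW_T$ link $j$ and $k$. Put $g=g_{|B|,\rho}$ and $\Lambda=T^{\eps'}$, where $0<\eps'\leq\eps/2$. Then
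\[
M=F\,e^{-i\Lambda g(P_B)}\,G\,\chi_{S,T^3}
\]
satisfies $(\E\|M\|^p)^{1/p}\leq C_{p,\eps'}T^{-\eps}$ for all $p<\infty$.
\end{lemma}

\begin{proof}[Proof of Proposition {\rm\ref{prop:key}}]
Assume that (I$_{n'}$) holds for all $n'<n$ and all sets $S$. We first prove (II$_n$), and then (I$_n$).

\vskip0.15cm
{\bf(1) Proof of (II$_n$).} We take $S=B$. If $r\geq T^2$, the operator in question is $O(1/T)$ for every $\omega$, by \eqref{eq:confine} and the bound $\|[\chi_{B,r},\cU_3]\|\lesssim T/r$.

In general we reduce the time scale. Put $T'=T^{1-\eps}$, and cut the two inner evolutions as
\[
\cU_2=\cU_2''\,\cU_1'\,\cU_2',\qquad \cU_3=\cU_3'\,\cU_4'\,\cU_3'',
\]
where $\cU_1',\dots,\cU_4'$ have duration $T'$. By \eqref{eq:confine}, we may multiply the whole operator on the right by $\chi_{B,T^3}$, with an error $O(T^{-2})$.

Apply \eqref{eq:disconn} to $\cU_1'$ and $\cU_4'$. Every resulting product that contains some $U_b(T')$ has the form
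\[
F\,U_{B'}(T')\,G\,\chi_{B,T^3},\qquad B'\subsetneq B,
\]
where $F$ contains the factor $\cU_1^c$ and $G$ contains the factor $\cU_4^c$. By Lemma \ref{lem:link} (i) and (iv), $F$ and $G$ link any $j\in B'$ and $k\in B\setminus B'$. These products are therefore negligible by the induction hypothesis. The norm of the remaining product is at most a constant times
\[
\big\|(\cU_1')^c\,\cU_2'\,(1-\chi_{B,r})\,\cU_3'\,(\cU_4')^c\big\|.
\]
This is an expression of the original type at the scale $T'$.

We repeat the reduction $m$ times, where $2(1-\eps)^m\leq\alpha$. The square of the time scale is then at most $r$, so the first case applies. Each of the finitely many errors is bounded in every $L^p$ by a fixed negative power of $T$. This proves (II$_n$).

\vskip0.15cm
{\bf(2) Proof of (I$_n$).} Let $\Lambda=T^{\eps'}$, with $\eps'\in(0,\eps/2]$ to be chosen, and put
\[
\tau_1=\Lambda/\lambda,\qquad t=(\tau-\tau_1)/4,\qquad r=\rho^\theta,\qquad g=g_{n,\rho}.
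\]
By \eqref{eq:scales}, we have $\tau_1\leq t$ for large $T$. Let $U_B^0$ be the group generated by $H_B-\Psi_{B,\rho}$, and recall that $\Psi_{B,\rho}=\lambda g(P_B)\chi_{B,r}$. The operator $g(P_B)$ commutes with $U_B$, $U_B^0$ and $\chi_{B,r}$. Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
\begin{split}
U_B(\tau_1)&=U_B^0(\tau_1)e^{-i\Lambda g(P_B)}\\
&\quad+i\lambda\int_0^{\tau_1}g(P_B)e^{-is\lambda g(P_B)}\,U_B(\tau_1-s)(1-\chi_{B,r})U_B^0(s)\,ds .
\end{split}
\end{equation}
If $n=1$, then $\chi_{B,r}=1$ and the integral vanishes. In this case (I$_1$) follows from Lemma \ref{lem:resample} and Lemma \ref{lem:link} (i).

Let $n\geq2$, and write
\[
U_B(\tau)=U_B(t)\,U_B(t)\,U_B(\tau_1)\,U_B(t)\,U_B(t).
\]
Apply \eqref{eq:disconn} to the first and last factors. Each $U_b(t)$ contains a factor $U_{B'}(t)$ with $j\in B'\subsetneq B$. The operators on its two sides contain $F$ and $G$ respectively, so they link $j$ and $k$. All these contributions are negligible by the induction hypothesis. We are left with
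\[
F\,U_B(t)^c\,U_B(t)\,U_B(\tau_1)\,U_B(t)\,U_B(t)^c\,G\,\chi_{S,T^3}.
\]
Insert \eqref{eq:duhamel}. The first summand is negligible by Lemma \ref{lem:resample}. The norm of the second is at most a constant times
\[
\lambda\int_0^{\tau_1}\big\|U_B(t)^c\;U_B(t+\tau_1-s)\;(1-\chi_{B,r})\;U_B^0(s)U_B(t)\;U_B(t)^c\big\|\,ds .
\]
The four evolutions in the integrand have durations in $[t,2t]$, and $r\geq(2t)^{\theta/(2\beta)}$ for large $T$. By (II$_n$) at the scale $2t$, the last expression is $O(\Lambda T^{-\delta'})$ in every $L^p$, where $\delta'>0$ does not depend on $\eps'$. Choosing $\eps'=\min\{\eps,\delta'\}/2$ completes the proof.
\end{proof}

It remains to prove Lemma \ref{lem:resample}. The difficulty is that $F$ and $G$ depend on the same random variables as $g$. We use the noncommutative Khintchine inequality in the following form \cite[Theorem 1.5]{Tro12}. Let $A_Q$ be finitely many $n_1\times n_2$ matrices, let $\epsilon_Q$ be independent random signs, and put
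\[
\sigma^2=\max\Big\{\Big\|\sum_QA_Q^*A_Q\Big\|,\ \Big\|\sum_QA_QA_Q^*\Big\|\Big\}.
\]
Then
\begin{equation}\label{eq:NCK}
\mathbb P\Big(\Big\|\sum_Q\epsilon_QA_Q\Big\|\geq u\Big)\leq(n_1+n_2)\,e^{-u^2/(2\sigma^2)},\qquad u>0 .
\end{equation}

\begin{proof}[Proof of Lemma {\rm\ref{lem:resample}}]
We condition on all variables except $\omega_Q:=\omega_{|B|,Q}$, $Q\in\cQ_\rho$, and now write $\omega=(\omega_Q)$. Every random factor in $M$ has the form
\begin{equation}\label{eq:form}
\exp\Big(-it\Big(h+\lambda\sum_Q\omega_QD_Q\Big)\Big),\qquad 0\leq t\leq T,\quad D_Q\geq0,\quad \Big\|\sum_QD_Q\Big\|\lesssim1,
\end{equation}
where $h=h^*$ and $D_Q$ do not depend on $\omega$. Indeed, for a propagator, $D_Q$ is a sum of operators $\phi_Q(P_C)\chi_{C,\rho^\theta}$. For the factor $e^{-i\Lambda g(P_B)}$ we have $D_Q=\phi_Q(P_B)$ and $t=\Lambda/\lambda$.

\vskip0.15cm
{\bf Step 1: Reduction to finite rank.} The operator $M$ commutes with $P_S$, and $\|[x_j,M]\|\lesssim T$. Hence its fibers $M(K)$ have Lipschitz constant $O(T)$. Let $f\in\ell^2(\Z^d)$ be the normalization of $e^{iK\cdot x_j}\chi(x_j/T^2)$. For every unit vector $v$ in the fiber space,
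\[
\|M(f\otimes v)-f\otimes M(K)v\|\lesssim T\cdot T^{-2}.
\]
Thus $\|M\|\leq\|M\one_{\{|x_j|\leq2T^2\}}\|+O(1/T)$. We include this last projection in $M$. Then $M$ vanishes on the orthogonal complement of a fixed subspace of dimension $T^{O(1)}$. We decompose
\[
M=\sum_{Q\in\cQ_\rho}M_Q,\qquad M_Q=F\,\one_Q(P_B)\,e^{-i\Lambda g(P_B)}\,G\,\chi_{S,T^3}\one_{\{|x_j|\leq2T^2\}} .
\]
The projections $\one_Q(P_B)$ sum to one and commute with $g(P_B)$. Since $F$ and $G$ link $j$ and $k$, \eqref{eq:scales} gives, for every $\omega$,
\begin{equation}\label{eq:var}
\Big\|\sum_QM_Q^*M_Q\Big\|+\Big\|\sum_QM_QM_Q^*\Big\|
\lesssim\sup_Q\|F\one_Q(P_B)\|^2+\sup_Q\|\one_Q(P_B)G\|^2\lesssim T^{-20\eps}.
\end{equation}

\vskip0.15cm
{\bf Step 2: The partial means are small.} Let $\E_Q$ denote integration in $\omega_Q$ alone. We claim that, uniformly in the other variables,
\begin{equation}\label{eq:mean}
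\|\E_QM_Q\|\leq C_a\Lambda^{-a}\qquad\text{for every }a>0 .
\end{equation}
Replace $\omega_Q$ by $z\in\mathbb C$. Each factor \eqref{eq:form} is entire in $z$. It is a contraction for $\operatorname{Im}z\leq0$, because $t\geq0$ and $D_Q\geq0$. Since $\phi_Q=1$ on $Q$, we have $M_Q=e^{-i\Lambda z}Y(z)$, where $Y$ is entire and $\|Y(z)\|\lesssim1$ in the lower half-plane.

Let $\widetilde w\in C_0^\infty(\mathbb C)$ be an almost analytic extension of $w$, so that $\bar\partial\widetilde w=O(|\operatorname{Im}z|^a)$ for every $a$. By Stokes' formula,
\[
\|\E_QM_Q\|\lesssim\int_{\operatorname{Im}z<0}|\bar\partial\widetilde w(z)|\,e^{-\Lambda|\operatorname{Im}z|}\,d^2z ,
\]
and \eqref{eq:mean} follows.

\vskip0.15cm
{\bf Step 3: A bound for the resampling generator.} Let $\cL=\sum_Q(1-\E_Q)$. We claim that, for every $\omega$,
\begin{equation}\label{eq:number}
\|\cL M\|\lesssim(\lambda T)^2\approx T^{4\eps}.
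\end{equation}
Let $\omega'$ be an independent copy of $\omega$, and put $u_Q=\omega_Q'-\omega_Q$. Let $\omega^Q$ be $\omega$ with $\omega_Q$ replaced by $\omega_Q'$. Then $-\cL M(\omega)$ is the mean over $\omega'$ of
\[
\sum_Q\big(M(\omega^Q)-M(\omega)\big).
\]
We apply Duhamel's formula twice. It expresses $M(\omega^Q)-M(\omega)$ as a bounded number of single and double time integrals, over intervals of length at most $T$, with the respective integrands
\[
-i\lambda u_Q\,X_1(\omega)D_QX_2(\omega),\qquad
-\lambda^2u_Q^2\,X_1(\omega)D_Q\,X_3(\omega^Q)\,D_Q'X_4(\omega).
\]
The $X_l$ are partial products of the factors of $M$, and $D_Q$, $D_Q'$ are as in \eqref{eq:form}. Among the $X_l$, only $X_3(\omega^Q)$ depends on $Q$.

For the first integrand we use $\|\sum_Qu_QD_Q\|\lesssim1$. For the second we use the inequality
\[
\Big\|\sum_QD_QZ_QD_Q'\Big\|\leq\Big\|\sum_QD_Q^2\Big\|^{1/2}\Big\|\sum_Q(D_Q')^2\Big\|^{1/2}\sup_Q\|Z_Q\|\lesssim\sup_Q\|Z_Q\|,
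\]
which holds for arbitrary operators $Z_Q$. This proves \eqref{eq:number}.

\vskip0.15cm
{\bf Step 4: Resampling.} Let $q=T^{-5\eps}$. Let $\eta_Q\in\{0,1\}$ have mean $q$, and be independent of one another and of $\omega,\omega'$. Put $\widetilde\omega_Q=\omega_Q'$ if $\eta_Q=1$, and $\widetilde\omega_Q=\omega_Q$ otherwise. Given $(\eta_Q)$, the vector $\widetilde\omega$ has the same law as $\omega$. Therefore $\widetilde\omega$ is independent of $(\eta_Q)$.

Define $s$ by $e^{-s}=1-q$. Then
\[
\E[M(\widetilde\omega)\mid\omega]=\prod_Q(1-q+q\E_Q)M=e^{-s\cL}M .
\]
The operators $e^{-s'\cL}$, $s'\geq0$, are averages. Hence \eqref{eq:number} gives
\begin{equation}\label{eq:close}
\|M-e^{-s\cL}M\|\leq s\sup_\omega\|\cL M\|\lesssim T^{-\eps}.
\end{equation}
We also have $\E[\eta_QM_Q(\widetilde\omega)\mid\omega]=q\,e^{-s\cL}\E_QM_Q$. Consequently,
\begin{equation}\label{eq:identity}
e^{-s\cL}M=\frac1q\,\E\Big[\sum_Q(q-\eta_Q)M_Q(\widetilde\omega)\,\Big|\,\omega\Big]+\sum_Qe^{-s\cL}\E_QM_Q .
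\end{equation}
The last sum has $\rho^d\leq T^d$ summands, so it is $O(1/T)$ by \eqref{eq:mean}.

Given $\widetilde\omega$, the coefficients $q-\eta_Q$ are independent, centered and bounded by one. The operators $M_Q(\widetilde\omega)$ may then be viewed as fixed matrices of size $T^{O(1)}$, since their ranges span a space of that dimension. Symmetrization, \eqref{eq:NCK} and \eqref{eq:var} yield
\[
\Big(\E\Big\|\sum_Q(q-\eta_Q)M_Q(\widetilde\omega)\Big\|^p\Big)^{1/p}\leq C_p\,T^{-10\eps}\sqrt{\log T}.
\]
By Jensen's inequality, the first term in \eqref{eq:identity} is $O(T^{-5\eps}\sqrt{\log T})$ in $L^p$. Together with \eqref{eq:close}, this proves the lemma.
\end{proof}

\section{Application: Asymptotic Completeness}\label{sec:app}
In this section we prove Theorem \ref{thm:main} and Corollary \ref{cor:prev}. It suffices to treat $t\to+\infty$, since $-H$ is a Hamiltonian of the same kind, with $\Phi$ and $\omega$ replaced by $-\Phi$ and $-\omega$.

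We take $S=[N]$, and abbreviate $U=U_{[N]}$ and $\chi_L=\chi_{[N],L}$. A partition is called {\it proper} if it has at least two clusters.

\begin{lemma}\label{lem:decouple}
Let $b$ be a proper partition, and let $j,k$ lie in different clusters of $b$. Let $X\in\cW_T$, $0\leq t\leq T$ and $1\leq L,L'\leq T^{1/\nu}$. Then the operators
\begin{equation}\label{eq:decouple}
\big(U(t)-U_b(t)\big)U_b(T)X\chi_L\qquad\text{and}\qquad \chi_{jk,L'}\,U_b(T)X\chi_L
\end{equation}
are negligible.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:link} (i) and (ii), $X\chi_L$ links any two particles. Moreover, $\chi_L=\chi_L\chi_{T^3}$. The operator $U_b(T)$ contains the factor $U_B(T)$, where $B$ is the cluster of $j$. Thus the second operator in \eqref{eq:decouple} is covered by (I$_{|B|}$).

For the first operator, remove the intercluster terms from $H$, one set $C$ at a time. By Lemma \ref{lem:link} (iii), this writes $U(t)-U_b(t)$ as a finite sum of operators, each of which links two particles from different clusters. Proposition \ref{prop:key} applies to each summand.
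\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}]
Put $L_m=2^{m/\nu}$ and $W_b(t)=U(t)^*U_b(t)$. Elements of $\cW_T$ have norm-continuous fibers, so a bound on their norm holds in every fiber $K$.

\vskip0.15cm
{\bf(1) Existence of the wave operators.} Let $b$ be proper, let $T=2^m$, and set
\[
a_m=\sup_{0\leq t\leq T}\big\|\big(U(t)-U_b(t)\big)U_b(T)\chi_{L_m}\big\|
=\sup_{0\leq t\leq T}\big\|\big(W_b(T+t)-W_b(T)\big)\chi_{L_m}\big\| .
\]
The norm is Lipschitz in $t$ with a bounded constant. Up to an error $O(1/T)$, we may therefore restrict $t$ to a net of $O(T^2)$ points. Lemma \ref{lem:decouple} then gives $\E a_m\leq C_p(T^{2/p-\delta}+T^{-1})$ for all $p$. Taking $p$ large and decreasing $\delta$, we find that $a_m=O(2^{-\delta m})$ almost surely.

For $2^m\leq t\leq2^{m+1}$ we have
\[
\big\|\big(W_b(t)-W_b(2^m)\big)\langle x\rangle_{[N]}^{-1}\big\|\leq a_m+2L_m^{-1}.
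\]
Summing over $m$ proves (i). It also shows that the fiber $W_b(K)$ of $W_b=W_b^+$ exists as a strong limit for every $K$. It is an isometry that intertwines $H_b(K)$ and $H(K)$.

In the same way, the second estimate of Lemma \ref{lem:decouple} gives, almost surely,
\begin{equation}\label{eq:escape}
\big\|\chi_{jk,L_m}U_b(2^m)\chi_{L_m}\big\|\to0\qquad\text{if $j,k$ lie in different clusters of $b$}.
\end{equation}

\vskip0.15cm
{\bf(2) An estimate for the states that do not scatter.} Let $R(K)$ be the projection onto the orthogonal complement of the ranges of all $W_b(K)$ with $b$ proper. It commutes with $H(K)$. For $Z\in\cW_T$, write $RZ\equiv0$ if $\sup_K\|R(K)Z(K)\|$ is bounded by a negligible random variable. Let $T=2^m$, $L=L_m$ and $r=L_{m-1}$. We claim that
\begin{equation}\label{eq:K}
R\,(1-\chi_r)\,U(2T)\,\chi_L\equiv0 .
\end{equation}

First let $b$ be proper and $X\in\cW_T$. Since $R(K)W_b(K)=0$, in each fiber we have
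\[
\|RU_b(T)X\chi_L\|=\|R(W_b(T)-W_b)X\chi_L\|
\leq\sum_{T'}\big\|\big(U(T')-U_b(T')\big)U_b(T')X\chi_L\big\|,
\]
where $T'=T,2T,4T,\dots$. As $\cW_T\subseteq\cW_{T'}$, Lemma \ref{lem:decouple} applies at every scale $T'$. Hence
\begin{equation}\label{eq:Rb}
R\,U_b(T)X\chi_L\equiv0 .
\end{equation}

By \eqref{eq:disconn} and Lemma \ref{lem:decouple}, the operator $U(2T)\chi_L$ differs by a negligible one from
\[
U(T)U(T)^c\chi_L+\sum_{b\ \rm proper}c_b\,U_b(2T)\chi_L .
\]
Here $\chi_rU_b(2T)\chi_L$ is negligible by Lemma \ref{lem:decouple}, and $RU_b(2T)\chi_L\equiv0$ by \eqref{eq:Rb}. It remains to show that $RZ\equiv0$ for
\[
Z=(1-\chi_r)\,U(T)\,U(T)^c\chi_L .
\]
In each fiber, $\|RZ\|=\|R\,U(T)U(T)Z\|$. Apply \eqref{eq:disconn} to the left factor $U(T)$. Then $RU_b(T)U(T)Z\equiv0$ by \eqref{eq:Rb}, and $U(T)^cU(T)Z$ is negligible by (II$_N$). This proves \eqref{eq:K}.

\vskip0.15cm
{\bf(3) These states are bound states.} Let $e_m$ be the supremum over $K$ of the norm in \eqref{eq:K}. Almost surely $\sum_me_m^{1/2}<\infty$, so we can fix $m_1$ with $\sum_{m>m_1}e_m^{1/2}<1/2$.

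Fix any $K$, and work in that fiber. Let $\psi\in\Ran R(K)$ be a unit vector, and put
\[
\psi'=U(2^{m+1})\psi\in\Ran R(K),\qquad a=\|(1-\chi_{L_{m-1}})\psi'\|.
\]
Splitting $\psi=\chi_{L_m}\psi+(1-\chi_{L_m})\psi$, we obtain
\[
a^2\leq\big\langle\psi',(1-\chi_{L_{m-1}})U(2^{m+1})\psi\big\rangle\leq e_m+a\,\|(1-\chi_{L_m})\psi\| .
\]
Therefore
\[
\|(1-\chi_{L_{m-1}})U(2^{m+1})\psi\|\leq e_m^{1/2}+\|(1-\chi_{L_m})\psi\| .
\]
We apply this successively with $m=l,l-1,\dots,m_1+1$. With $s_l=\sum_{m_1<m\leq l}2^{m+1}$, the result is
\[
\|(1-\chi_{L_{m_1}})U(s_l)\psi\|\leq\sum_{m>m_1}e_m^{1/2}+\|(1-\chi_{L_l})\psi\| .
\]
Thus $\|\chi_{L_{m_1}}U(s_l)\psi\|\geq1/2$ for all large $l$.

Let $\psi_1,\dots,\psi_J\in\Ran R(K)$ be orthonormal. The vectors $U(s_l)\psi_1,\dots,U(s_l)\psi_J$ are again orthonormal, so $J/4\leq\|\chi_{L_{m_1}}\|_{HS}^2$. This Hilbert--Schmidt norm is taken in the fiber, where it is finite and independent of $K$. Hence the rank of $R(K)$ is bounded uniformly in $K$. Its range is invariant under $H(K)$, and so it is spanned by eigenvectors.

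Conversely, \eqref{eq:escape} shows that $U_b(2^m)\to0$ weakly in each fiber when $b$ is proper. Every eigenvector of $H(K)$ is therefore orthogonal to $\Ran W_b(K)$. We conclude that $R(K)=P_{pp}(H(K))$. This proves (iii), and gives
\begin{equation}\label{eq:span}
\cH=\Ran\Pi_{[N]}\oplus\overline{\sum_{b\ \rm proper}\Ran W_b}.
\end{equation}

\vskip0.15cm
{\bf(4) Completeness.} The operators $\Omega_b^+=W_b\Pi_b$ exist by (i). We use induction on $N$, the case $N=1$ being trivial. Let $b$ be proper, and let $c$ be a partition that refines $b$. The limit
\[
W_c^b=\slim_{t\to+\infty}U_b(t)^*U_c(t)
\]
is a tensor product of wave operators of the subsystems $B\in b$. By the induction hypothesis, $\cH=\bigoplus_c\Ran(W_c^b\Pi_c)$, where $c$ runs over $b$ and its refinements. Since $W_bW_c^b=W_c$, we get $\Ran W_b=\bigoplus_c\Ran\Omega_c^+$. By \eqref{eq:span}, the ranges of all the $\Omega_c^+$ span $\cH$.

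It remains to check orthogonality. Let $b\neq c$. After exchanging them if necessary, we can find particles $j,k$ in one cluster of $b$ and in different clusters of $c$. Orbits in a pure point subspace are precompact. Dominated convergence in the cluster momentum therefore gives, for every $\psi$,
\[
\lim_{L\to\infty}\sup_t\|(1-\chi_{jk,L})U_b(t)\Pi_b\psi\|=0 .
\]
On the other hand, $\chi_{jk,L_m}U_c(2^m)\to0$ strongly by \eqref{eq:escape}. Hence
\[
\langle\Omega_b^+\psi,\Omega_c^+\psi'\rangle=\lim_{m\to\infty}\langle U_b(2^m)\Pi_b\psi,U_c(2^m)\Pi_c\psi'\rangle=0 .
\]
This proves (ii).

\vskip0.15cm
{\bf(5) The singular continuous spectrum.} By step (3), the continuous subspace of $H(K)$ is spanned by the ranges of the $W_b(K)$ with $b$ proper. On each of these ranges, $H(K)$ is unitarily equivalent to $H_b(K)$. Thus (iv) follows from Proposition \ref{prop:ac}.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor:prev}}]
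By \eqref{eq:pertnorm}, the map $\omega\mapsto\Psi^\omega$ is continuous from a compact product space into the permutation-invariant part of $\mathfrak B_\mu$. The law of $\Psi^\omega$ is therefore a compactly supported probability measure. By the RAGE theorem in each fiber,
\[
\Pi_B=\slim_{r\to\infty}\ \slim_{T\to\infty}\frac1T\int_0^TU_B(t)^*\chi_{B,r}U_B(t)\,dt .
\]
So Definition \ref{def:AC} amounts to countably many conditions on Borel functions of $\Phi$, and it defines a Borel set. Every translate of this set has full measure by Theorem \ref{thm:main}. Density follows by letting $\kappa\to0$.
\end{proof}

\appendix
\section{Absolute Continuity of the Cluster Hamiltonians}\label{app:ac}
We use spectral averaging in the following form \cite[Section 4]{CH94}. If $h$ is self-adjoint, $D\geq0$ is bounded and $I$ is an interval, then
\begin{equation}\label{eq:SA}
\Big\|\int w(s)\,D^{1/2}\,\one_I(h+sD)\,D^{1/2}\,ds\Big\|\leq C_w|I| .
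\end{equation}

\begin{proposition}\label{prop:ac}
Let $b$ be a proper partition. Almost surely, $H_b(K)$ has purely absolutely continuous spectrum for almost every $K$.
\end{proposition}

\begin{proof}
By Fubini's theorem we may fix $K$. Diagonalizing the cluster momenta, we write
\[
H_b(K)=\int_{\Xi}^\oplus h(\xi)\,d\xi,\qquad h(\xi)=\sum_{B\in b}H_B(\xi_B),\qquad \Xi=\Big\{(\xi_B)_{B\in b}:\sum_{B\in b}\xi_B=K\Big\}.
\]
Let $v$ be a standard basis vector of the space on which $h(\xi)$ acts, and let $\varsigma_\xi$ be its spectral measure. The vectors $f(\xi)v$, with $f$ bounded, span a dense subspace. It therefore suffices to show that $\varsigma=\int_\Xi\varsigma_\xi\,d\xi$ is almost surely absolutely continuous.

Choose a cluster $A\in b$ of maximal size $n$. For $\xi,\xi'\in\Xi$ put
\[
\ell=\min_{B\in b}\operatorname{dist}(\xi_A,\xi'_B),
\]
and assume that $\ell>0$. There is a dyadic $\rho\leq C_v/\ell$ such that $\chi_{A,\rho^\theta}v=v$, and such that the cube $Q\in\cQ_\rho$ containing $\xi_A$ satisfies $\phi_Q(\xi'_B)=0$ for all $B\in b$.

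Since $n$ is maximal, the variable $\omega_{n,Q}$ enters $H_b$ only through the terms $\Psi_{B,\rho}$ with $B\in b$ and $|B|=n$. Thus $h(\xi')$ does not depend on it. Moreover,
\[
h(\xi)=h+\omega_{n,Q}D,
\]
where $h$ does not depend on $\omega_{n,Q}$, $D\geq0$, and $Dv=cv$ with $c\geq\kappa\rho^{-\beta}$. By \eqref{eq:SA}, the mean of $\varsigma_\xi(I)$ over $\omega_{n,Q}$ is $O(\ell^{-\beta}|I|)$. Consequently, for every $\eta>0$,
\[
\E\,(\varsigma\otimes\varsigma)\{(E,E'):|E-E'|\leq\eta\}\lesssim\eta\iint_{\Xi\times\Xi}\ell^{-\beta}\,d\xi\,d\xi'\lesssim\eta .
\]
The last integral is finite because $\xi_A$ is uniformly distributed on $\T^d$ and $\beta<d$.

By Fatou's lemma, almost surely the functions $\eta^{-1}\one_{[0,\eta]}*\varsigma$ are bounded in $L^2(\R)$ along a sequence $\eta\to0$. Hence $\varsigma$ has a density in $L^2(\R)$.
\end{proof}

\end{document}
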